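\documentclass[11pt,a4paper]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage{times,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}{Definition}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\corank}{corank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\loss}{loss}
\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal B}
\newcommand{\cP}{\mathcal P}

\begin{document}

\title{Maximum Matching Size in General Graphs\\ via One Explicit Matrix}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The rank of the Tutte matrix of a graph is twice the size of a maximum
matching, so a random substitution computes that size in RNC. Bipartite
matching was recently shown to be in NC. For general graphs, the published
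deterministic NC algorithms reach a relative error that is only inverse
polylogarithmic in the number $n$ of vertices. For every $n$ and $\eps$, we
construct one integer skew-symmetric matrix, with entries of
$n^{O(1)}(1/\eps)^{O(\log(1/\eps))}$ bits, whose restriction to the edges of
any graph has rank within $\eps n$ of the rank of the Tutte matrix. As a
consequence, the size of a maximum matching in an arbitrary graph can be
approximated in deterministic NC within a factor $1-2^{-\sqrt{\log n}}$. The
proof shows that if a substitution loses rank on some graph and no change of
two entries helps, then it loses $4/3$ times as much on another graph. Our
algorithm returns the size and not the matching, and it leaves open whether
the exact problem is in NC.
\end{abstract}

\section{Introduction}

Maximum matching is a basic test case for derandomization in parallel
computing. Tutte \cite{Tut} expressed the existence of a perfect matching as
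the non-vanishing of a symbolic determinant. Lov\'asz \cite{Lov} turned this
into a randomized algorithm, and a matching can also be found in RNC
\cite{KUW,MVV}. Deterministic algorithms with polylogarithmic time and
quasi-polynomially many processors were given for bipartite graphs by Fenner,
Gurjar and Thierauf \cite{FGT}, and for general graphs by Svensson and
Tarnawski \cite{ST}, who use $n^{O(\log^2 n)}$ processors. The bipartite
problem has now been placed in NC by Chatterjee, Ghosh, Gurjar, Raj and
Thierauf \cite{CGGRT}; see also \cite{KS}. Their method computes a
noncommutative rank. For the Tutte matrix that rank measures fractional
matchings, and so it does not detect the obstructions caused by odd sets.

For general graphs one can instead ask how small an error is attainable in
NC. Fischer, Goldberg, Haglin and Plotkin \cite{FGHP} find a
$(1-\eps)$-approximate matching with $n^{O(1/\eps)}$ processors. The algorithms
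of \cite{FMU,HS} take a number of rounds polynomial in $1/\eps$ and $\log n$,
and so reach $\eps=1/\mathrm{polylog}(n)$ in polylogarithmic time. All of them
search for augmenting paths of length about $1/\eps$, and pay for this length
either exponentially in processors or polynomially in time. In this paper, we
show that both costs can be avoided if only the size of the matching is wanted.

\paragraph{Contribution.}
We give a deterministic algorithm that approximates the size of a maximum
matching in any graph within a factor $1-\eps$. It uses
\[
 n^{O(1)}\,(1/\eps)^{O(\log(1/\eps))}\ \text{ processors and }\ (\log n)^{O(1)}\ \text{ time}
\]
for every $\eps\ge 1/n$, with exponents that do not depend on $\eps$. This is an
NC algorithm for $\eps=2^{-\sqrt{\log n}}$. At the other end of the range,
$\eps=1/n$, it gives the exact size with $n^{O(\log n)}$ processors. Behind
the algorithm is a single substitution for the Tutte variables that has
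additive error at most $\eps n$ on all $n$-vertex graphs at once.

We build the substitution in $O(\log(1/\eps))$ rounds, and measure progress by
the largest loss of rank over all graphs. The main step is to show that a graph
with nearly the largest loss can be improved by perturbations of order at most
two. If it could not, then the kernel of its matrix would exhibit a family of
blossoms, and by cutting the graph along their boundary we would obtain a graph
with a still larger loss. A second step makes the rounds cheap. Each round
rescales the rows and columns of one fixed matrix, so it multiplies the bit
length only by a polynomial in $1/\eps$ and $\log n$, even for dense graphs.

Several ingredients come from earlier work. Reading blossoms off the kernel of
a locally optimal substitution is the idea of Geelen's sequential algorithm
\cite{Gee}, which was recently used to put matching in catalytic logspace
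\cite{CDKMS}. Bl\"aser, Jindal and Pandey \cite{BJP} approximate symbolic rank
sequentially by perturbations of bounded order. Splitting a long augmenting
path into disjoint obstructions is in the spirit of Hopcroft and Karp
\cite{HK}. Our rank estimate uses operator scaling \cite{Gur} followed by a
moment computation, in the manner of \cite{BDWY}.

The result falls short of an NC algorithm for matching in two ways. It does not
output a matching, and its error is not polynomially small. An NC algorithm
with $\eps=n^{-a}$ for any constant $a>0$ would compute the size exactly, when
run on polynomially many disjoint copies of the graph.

\paragraph{Organization.}
Section~\ref{sec:pre} sets up the linear algebra. Section~\ref{sec:main}
presents the matrix and the approximation algorithm, and
Section~\ref{sec:proof} proves the guarantee for the matrix. Four supporting
proofs are in the appendix.

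\section{Preliminaries}\label{sec:pre}

\subsection{Matchings and skew-symmetric matrices}

All fields have characteristic zero, and logarithms are to base two. Graphs are
simple and have vertex set $V=\{1,\dots,n\}$. A graph on a subset of $V$ is
completed with isolated vertices. We write $\nu(H)$ for the size of a maximum
matching of $H$. For a matrix $T$, the submatrix with rows $I$ and columns $J$
is $T[I,J]$, and $T[I]=T[I,I]$. For column vectors we put
$\alpha\wedge\beta=\alpha\beta^{\top}-\beta\alpha^{\top}$.

\begin{definition}
A \emph{weighting} is a skew-symmetric $n\times n$ matrix $W$. For a graph $H$,
the matrix $W_H$ agrees with $W$ on the edges of $H$ and is zero elsewhere.
Define
\[
 \loss_W(H)=2\nu(H)-\rank W_H,\qquad \Lambda(W)=\max_H\ \loss_W(H),
\]
where the maximum is over all graphs on $V$.
\end{definition}

A skew-symmetric matrix has even rank, which is attained by a nonsingular
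principal submatrix. A nonsingular principal submatrix of $W_H$ has a nonzero
Pfaffian, so its index set is covered by a matching. Hence the loss is an even
nonnegative integer. It is additive over vertex-disjoint unions of graphs. The
rank of a matrix with polynomial entries is taken over the field of rational
functions, and it cannot increase when values are substituted. In particular,
adding to $W$ weightings multiplied by new indeterminates does not increase any
loss.

We use Gallai's lemma \cite{LP}: if $H$ is connected and $\nu(H-v)=\nu(H)$ for
every vertex $v$, then $H$ is \emph{factor-critical}, that is, $H-v$ has a
perfect matching for every $v$.

\subsection{Background on rank under perturbation}\label{sec:pert}

Let $T=W_H$. Choose $I\subseteq V$ with $T[I]$ nonsingular and $|I|=\rank T$.
Let $N$ be $T[I]^{-1}$, padded with zeros to an $n\times n$ matrix. Then $N$ is
skew-symmetric and $TNT=T$. Let $K$ be the matrix whose columns form a basis of
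$\ker T$ and whose rows outside $I$ form the identity. Write $\kappa_v$ for row
$v$ of $K$, as a column vector.

Let $Y$ be a weighting supported on the edges of $H$, with $(T+Y)[I]$
invertible, and let $N_Y$ be the padded inverse. In the basis formed by the unit
vectors $e_i$, $i\in I$, and the columns of $K$, the Schur complement of
$(T+Y)[I]$ in $T+Y$ is $S(Y)=K^{\top}YK-K^{\top}YN_YYK$. The change of basis is
unitriangular. Thus, for $J\subseteq V\setminus I$,
\begin{align}
 \rank(T+Y)&=\rank T+\rank S(Y),\label{eq:rank}\\
 \det\,(T+Y)[I\cup J]&=\det\,(T+Y)[I]\cdot\det S(Y)[J].\label{eq:det}
\end{align}
As a power series in $Y$, we have $S(Y)=F_1(Y)-F_2(Y)+O(Y^3)$, where
\[
 F_1(Y)=K^{\top}YK,\qquad F_2(Y)=K^{\top}YNYK .
\]
We call $F_1$ and $F_2$ the \emph{forms} of $(W,H)$. The \emph{generic rank} of
a form is its rank when $Y$ has an independent indeterminate $y_e$ on every edge
$e$ of $H$. A form \emph{vanishes} if its generic rank is zero. The coefficient
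of $y_{uv}$ in $F_1$ is $\kappa_u\wedge\kappa_v$. If $z$ is a new
indeterminate, then the lowest term of $S(zY)$ gives
\begin{equation}\label{eq:gain}
 \rank(T+zY)-\rank T\ \ge\
 \begin{cases}\rank F_1(Y)&\text{always},\\
 \rank F_2(Y)&\text{if }F_1(Y)=0.\end{cases}
\end{equation}

\subsection{Small point sets for linear matrices}

The following lemma is proven in Appendix~\ref{app:points}. Its size bound
depends on the ratio $m/\rho_0$, and only logarithmically on $m$ itself.

\begin{lemma}\label{lem:points}
For $m\ge2$ and $\rho_0>0$ there is a set $\cP(m,\rho_0)\subseteq\Z^m$ with the
following property. If $M_1,\dots,M_m$ are matrices of rank at most $4$, and
$\sum_i y_iM_i$ has rank $\rho\ge\rho_0$ for indeterminates $y_i$, then
$\rank\sum_i p_iM_i\ge\rho/20$ for some $p\in\cP(m,\rho_0)$. The size of the set
and the absolute values of its entries are at most
$((2+m/\rho_0)\log m)^{O(1)}$. It can be constructed in time polylogarithmic,
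and with a number of processors polynomial, in $m+m/\rho_0$.
\end{lemma}

Let $p^{(0)},\dots,p^{(q-1)}$ be these points. The \emph{curve} of
$\cP(m,\rho_0)$ is the polynomial map $\gamma$ of degree less than $q$ with
$\gamma(j)=(q-1)!\,p^{(j)}$ for all $j$. By Lagrange's formula its coefficients
are integers. Under the hypotheses of the lemma, a new indeterminate $s$
satisfies
\begin{equation}\label{eq:curve}
 \rank\sum_i\gamma_i(s)M_i\ \ge\ \rho/20 .
\end{equation}

\section{Main result: One matrix for all graphs}\label{sec:main}

We first describe the weighting, in Section~\ref{sec:matrix}. It has additive
error $\eps n$. Section~\ref{sec:alg} converts this into a multiplicative
guarantee.

\subsection{Construction of the weighting}\label{sec:matrix}

The input is $n\ge2$ and $0<\eps\le1/2$. We have not optimized the constants.
Put
\[
 c=\frac1{64000},\qquad \rho_0=\frac{c^2\eps n}{32},\qquad
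 r=\Big\lceil\frac{48}{c^2}\ln\frac2\eps\Big\rceil .
\]

\medskip
\noindent{\bf The construction}
\smallskip\hrule

\paragraph{A. Choosing a direction.}
Let $C=C(\tau)$ be the curve of $\cP(n^2,1)$, arranged as an $n\times n$ matrix.
Let $\gamma$ be the curve of $\cP(n,\rho_0)$. Define the weighting $X(s,s')$ by
\[
 X(s,s')_{uv}=\gamma_u(s)\,C_{uv}\,\gamma_v(s')-\gamma_v(s)\,C_{vu}\,\gamma_u(s').
\]

\paragraph{B. Adding directions.}
Start from $W^{(0)}=0$. For $j=1,\dots,r$, take six new indeterminates and set
\[
 W^{(j)}=W^{(j-1)}+z_j\,X(s_{j1},s_{j2})+z_j'\,X(s_{j3},s_{j4}).
\]
All rounds share the same $\tau$. Thus $W^{(r)}$ has $p=6r+1$ indeterminates.

\paragraph{C. Substituting integers.}
Choose an integer $h\ge\log n$ such that, in each entry of $W^{(r)}$, the
absolute values of the coefficients sum to at most $2^h$. For each indeterminate
$x$ in turn, with $\Delta_x$ a bound on the degree of the entries in $x$, set
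\[
 \beta=\lceil 4ph/\eps\rceil,\qquad x\leftarrow 2^{\beta},\qquad
 h\leftarrow h+\Delta_x\beta .
\]
Output the resulting integer weighting $W$.

\medskip\hrule\medskip

Section~\ref{sec:proof} proves the following guarantee.

\begin{theorem}\label{thm:main}
The weighting $W$ satisfies
\[
 2\nu(H)-\eps n\ \le\ \rank W_H\ \le\ 2\nu(H)
 \qquad\text{for every graph $H$ on $n$ vertices.}
\]
Its entries have $n^{O(1)}(1/\eps)^{O(\log(1/\eps))}$ bits. It can be computed
deterministically in time $(\log(n/\eps))^{O(1)}$ with
$n^{O(1)}(1/\eps)^{O(\log(1/\eps))}$ processors.
\end{theorem}

\subsection{The approximation algorithm}\label{sec:alg}

When $\nu(G)$ is much smaller than $n$, we first merge vertices by hashing, a
standard reduction in streaming algorithms \cite{AKLY}.

\begin{theorem}\label{thm:alg}
Given an $n$-vertex graph $G$ and $1/n\le\eps\le1/2$, one can deterministically
compute an integer $\mu$ with $(1-\eps)\nu(G)\le\mu\le\nu(G)$ in time
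$(\log n)^{O(1)}$ with $n^{O(1)}(1/\eps)^{O(\log(1/\eps))}$ processors. In
particular, the problem is in NC for $\eps=2^{-\sqrt{\log n}}$.
\end{theorem}

\begin{proof}
For each power of two $k$ with $2\le k\le4n/\eps$, take a family of $n^{O(1)}$
maps $f:V\to\{1,\dots,k\}$ in which any two vertices collide with probability at
most $1/k$ \cite{CW}. Let $G^f$ be the graph on $k$ vertices with an edge
$f(u)f(v)$ for each edge $uv$ of $G$ with $f(u)\ne f(v)$. Let $W$ be the
weighting of Theorem~\ref{thm:main} for $k$ vertices and error $\eps^2/8$.
Output the maximum $\mu$ of $\frac12\rank W_{G^f}$ over all $k$ and $f$. The rank
of an integer matrix $T$ can be read from the characteristic polynomial of
$T^{\top}T$, which is computable within the stated bounds \cite{Ber}.

A matching of $G^f$ lifts to a matching of $G$, so $\mu\le\nu:=\nu(G)$. For the
lower bound, assume $\nu\ge1$ and consider the value $k$ with
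$4\nu/\eps\le k<8\nu/\eps$. The $2\nu$ vertices of a maximum matching contain at
most $2\nu^2/k\le\eps\nu/2$ colliding pairs in expectation. Discarding one
matching edge per colliding pair shows that $\nu(G^f)\ge(1-\eps/2)\nu$ for some
$f$. For this $f$,
\[
 \mu\ \ge\ \nu(G^f)-\eps^2k/16\ \ge\ (1-\eps)\nu .\qedhere
\]
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We will show that each round of Step B reduces $\Lambda$ by a constant factor,
until it is at most $\eps n/2$. The first lemma says that a graph that cannot be
improved at order one or two is far from having the largest loss.

\begin{lemma}\label{lem:local}
If both forms of $(W,H)$ vanish, then $\loss_W(H)\le\frac34\Lambda(W)$.
\end{lemma}

\begin{proof}
Use the notation of Section~\ref{sec:pert}. Put
\[
 k=\dim\ker T,\qquad g=n-2\nu(H),\qquad d=\loss_W(H)=k-g .
\]
Let $D=\{v:\kappa_v\ne0\}$, and let $A$ be the set of vertices outside $D$ that
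have a neighbor in $D$. Partition $D$ into \emph{classes}, where $u$ and $v$ are
in the same class if $\kappa_u$ and $\kappa_v$ are parallel. Fix a nonzero vector
$\phi_P$ for each class $P$, so that $\kappa_v=\theta(v)\phi_P$ for $v\in P$,
with $\theta(v)\neq0$.

Since $F_1$ vanishes, each component $B$ of $H[D]$ lies in one class. Let
$\theta_B$ be the vector that equals $\theta$ on $B$ and is zero elsewhere. The
rows of $TK=0$ indexed by $B$ show that $T\theta_B$ is zero on $B$. It is
therefore supported on $A$. Define a matrix $Q$, with rows indexed by $A$ and
columns indexed by the components, by
\[
 Q_{aB}=(T\theta_B)_a .
\]
This entry is zero unless $a$ has a neighbor in $B$. Every vector of $\ker T$ has
the form $\sum_B\lambda_B\theta_B$ with $Q\lambda=0$, where $\lambda_B$ depends
only on the class of $B$.

A vertex $a\in A$ is \emph{private} to a class $P$ if all of its neighbors in $D$
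lie in $P$. Let $P^+$ consist of $P$ and its private vertices. The sets $P^+$ are
pairwise disjoint. Call $P$ \emph{faulty} if some subgraph of $H[P^+]$ has
positive loss. Losses are even and additive, so the number $q$ of faulty classes
satisfies
\begin{equation}\label{eq:faulty}
 q\le\Lambda(W)/2 .
\end{equation}
Let $\cB$ be the set of components in non-faulty classes. Let $A'$ be the set of
vertices of $A$ with a neighbor in a member of $\cB$. We use two claims, proven
in Appendices~\ref{app:blossom} and~\ref{app:zero}. The first says that the
members of $\cB$ behave like contracted blossoms.

\begin{claim}\label{cl:blossom}
For every $B\in\cB$, the graph $H[B]$ is factor-critical and $\corank T[B]=1$.
Moreover, let $B_1,\dots,B_t\in\cB$ and $a_1,\dots,a_t\in A$ be distinct, with
$a_i$ adjacent to $B_i$. Then the loss of the subgraph induced by
$\bigcup_i(B_i\cup\{a_i\})$ is at least the corank of the square matrix
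$(Q_{a_iB_j})_{i,j}$.
\end{claim}

\begin{claim}\label{cl:zero}
$N_{a'a}=0$ for all $a\in A'$ and $a'\in A$.
\end{claim}

We now find one subgraph with large loss on each side of $A'$.

\emph{The blossom side.}
Fix a maximum matching of $H$. Each $B\in\cB$ has odd size, and its neighbors
outside $B$ lie in $A'$. Hence all but at most $g$ members of $\cB$ contain a
vertex matched into $A'$. Let these members be $B_1,\dots,B_t$, and choose a
partner $a_i\in A'$ for each. Consider the vectors of $\ker T$ that are zero on
the $q$ faulty classes and on the at most $g$ remaining members of $\cB$. Each of
these requirements is one linear condition, so such vectors form a space of
dimension at least $k-q-g=d-q$. Their coefficient vectors $\lambda$ lie in the
kernel of $(Q_{a_iB_j})_{i,j}$. By Claim~\ref{cl:blossom}, some graph on a subset
of $A'\cup\bigcup\cB$ has loss at least $d-q$.

\emph{The other side.}
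Let $R=V\setminus(A'\cup\bigcup\cB)$. For $a\in A$ we have $\kappa_a=0$. Thus
$e_a$ is orthogonal to $\ker T$, so it lies in the image of $T$, and
\begin{equation}\label{eq:image}
 TNe_a=e_a\qquad(a\in A).
\end{equation}
The vectors of $\ker T$ are zero on $A'$. By Claim~\ref{cl:zero}, so are the
vectors $Ne_a$ for $a\in A'$. By \eqref{eq:image}, all of these lie in the kernel
of $T[V\setminus A']$, and they span a space of dimension $k+|A'|$. Every member
of $\cB$ is a component of $H-A'$ and has corank one. Hence
\[
 \corank T[R]\ \ge\ k+|A'|-|\cB| .
\]
Let $g_R=|R|-2\nu(H[R])$. Every matching of $H-A'$ leaves at least $|\cB|+g_R$
vertices of $V\setminus A'$ exposed, so $g\ge|\cB|+g_R-|A'|$. Therefore
\[
 \loss_W(H[R])=\corank T[R]-g_R\ \ge\ k-g=d .
\]

The two subgraphs are vertex-disjoint, so $\Lambda(W)\ge2d-q$. With
\eqref{eq:faulty}, this gives $\frac32\Lambda(W)\ge2d$.
\end{proof}

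Next we make Lemma~\ref{lem:local} quantitative.

\begin{lemma}\label{lem:second}
If the form $F_1$ of $(W,H)$ vanishes, then $F_2$ has generic rank at least
$\loss_W(H)-\frac34\Lambda(W)$.
\end{lemma}

\begin{proof}
For a set $U$ of edges of $H$, let $Y^U$ be the weighting with independent
indeterminates on $U$ and zeros elsewhere. Put
$G(U)=\rank(T+Y^U)-\rank T$. Choose $U$ maximal under inclusion subject to
$G(U)\ge|U|$; the empty set satisfies this condition.

Both forms of $(W+Y^U,H)$ vanish. Otherwise some monomial of degree one or two
has a nonzero coefficient in the corresponding series $S$. By \eqref{eq:rank},
adding new indeterminates on at most two edges $e,f$ then raises the rank, and
by parity it raises it by at least two. Adding a new indeterminate on an edge of
$U$ changes no rank. So $U\cup\{e,f\}$ is larger than $U$ and also satisfies the
condition, a contradiction. Lemma~\ref{lem:local} now gives
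\[
 \loss_W(H)-G(U)\ \le\ \tfrac34\Lambda(W+Y^U)\ \le\ \tfrac34\Lambda(W).
\]

It remains to show that $F_2(Y^U)$ has rank at least $G(U)$. By \eqref{eq:rank},
there is a set $J$ of size $G(U)$ with $\det S(Y^U)[J]\ne0$. Apply
\eqref{eq:det} with $Y=Y^U$. The left side is a nonzero polynomial of degree at
most $2|U|\le2|J|$, since each indeterminate occurs in two entries. As $F_1$
vanishes, the right side has no term of degree less than $2|J|$, and its part of
degree $2|J|$ is $\det T[I]\cdot\det(-F_2(Y^U)[J])$. This part must therefore be
nonzero.
\end{proof}

The next lemma shows that the direction $X$ of Step A attains a constant
fraction of the generic rank of the linear maps that we need. The matrices $K$
and $Z$ in it may depend on $\tau$ in any way. This is what allows all rounds to
share $\tau$. The proof is in Appendix~\ref{app:direction}.

\begin{lemma}\label{lem:direction}
Let $H$ be a graph. Let $K$ and $Z$ be $n\times k$ matrices over a field
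$\F\supseteq\Q(\tau)$, and let $\kappa_v$ denote the rows of $K$. For weightings
$Y$ supported on $H$, let $L$ be one of the following maps:
\begin{itemize}
\item[(a)] $L(Y)=K^{\top}YK$;
\item[(b)] $L(Y)=K^{\top}YZ+Z^{\top}YK$, where we assume
$\kappa_u\wedge\kappa_v=0$ for every edge $uv$ of $H$.
\end{itemize}
If $L$ has generic rank $\rho\ge\rho_0/c$, and $s,s'$ are indeterminates over
$\F$, then $\rank L(X(s,s')_H)\ge c\rho$.
\end{lemma}

We can now analyze one round.

\begin{lemma}\label{lem:round}
If $\Lambda(W^{(j-1)})>\eps n/2$, then
$\Lambda(W^{(j)})\le(1-c^2/48)\,\Lambda(W^{(j-1)})$.
\end{lemma}

\begin{proof}
Write $W=W^{(j-1)}$, $W'=W^{(j)}$ and $\Lambda=\Lambda(W)$. No loss increases from
$W$ to $W'$. It therefore suffices to consider a graph $H$ with
$\loss_W(H)>\frac78\Lambda$, and to show that
\begin{equation}\label{eq:goal}
 \rank W'_H\ \ge\ \rank W_H+c^2\Lambda/48 .
\end{equation}
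Let $\rho$ be the generic rank of the form $F_1$ of $(W,H)$.

Suppose first that $\rho\ge\Lambda/32$. Then $\rho\ge\rho_0/c$. By
Lemma~\ref{lem:direction}(a) and \eqref{eq:gain}, the rank grows by at least
$c\Lambda/32$, and \eqref{eq:goal} holds.

Now suppose that $\rho<\Lambda/32$. Choose a maximal family of edges
$u_1v_1,\dots,u_tv_t$ of $H$ such that the $2t$ vectors
$\kappa_{u_i},\kappa_{v_i}$ are linearly independent. Putting $1$ on these edges
and $0$ on all others shows that $2t\le\rho$. Let $V_0$ be the set of their ends,
and let $H'$ be obtained from $H$ by deleting all edges that meet $V_0$.

By independence, the kernel of $W_H$ projects onto $\F^{V_0}$. So the rows and
columns of $W_H$ indexed by $V_0$ are combinations of the others, and
$\rank W_{H'}=\rank W_H$. Counting dimensions, $\ker W_{H'}$ is spanned by the
unit vectors of $V_0$ and the vectors of $\ker W_H$ that are zero on $V_0$. By
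maximality of the family, the two coordinates of any edge of $H'$ are linearly
dependent on this space. Hence the form $F_1$ of $(W,H')$ vanishes. Also
$\nu(H')\ge\nu(H)-2t$, so
\[
 \loss_W(H')\ \ge\ \tfrac78\Lambda-4t\ \ge\ \tfrac{13}{16}\Lambda .
\]

From here on, $K$, $N$ and $F_2$ refer to $(W,H')$. By Lemma~\ref{lem:second},
$F_2$ has generic rank at least $\Lambda/16$. Consider its polarization
\[
 \Psi(Y,Y')=F_2(Y+Y')-F_2(Y)-F_2(Y')=K^{\top}YNY'K+K^{\top}Y'NYK .
\]
Since $\Psi(Y,Y)=2F_2(Y)$, its generic rank is also at least $\Lambda/16$. As a
function of $Y$, it has the form in Lemma~\ref{lem:direction}(b) with $Z=NY'K$,
and the same holds with $Y$ and $Y'$ exchanged. Moreover
$c\Lambda/16\ge\rho_0/c$. Apply that lemma first to $Y$, keeping $Y'$ generic,
and then to $Y'$. For $X_1=X(s_{j1},s_{j2})_{H'}$ and
$X_2=X(s_{j3},s_{j4})_{H'}$ we obtain
\[
 \rank\Psi(X_1,X_2)\ \ge\ c^2\Lambda/16 .
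\]
So $\rank F_2(Y)\ge c^2\Lambda/48$ for one of $Y=X_1$, $Y=X_2$ and $Y=X_1+X_2$. In
each case $W_{H'}+zY$ is a specialization of $W'_{H'}$. By \eqref{eq:gain},
\[
 \rank W'_{H'}\ \ge\ \rank W_{H'}+c^2\Lambda/48\ =\ \rank W_H+c^2\Lambda/48 .
\]
Finally, $W'_{H'}$ is a principal submatrix of $W'_H$ padded with zeros. This
proves \eqref{eq:goal}.
\end{proof}

Since $\Lambda(W^{(0)})\le n$, Lemma~\ref{lem:round} and the choice of $r$ give
$\Lambda(W^{(r)})\le\eps n/2$. It remains to control Step C.

\begin{lemma}\label{lem:subst}
Each substitution in Step C increases $\Lambda$ by at most $\eps n/(2p)$.
\end{lemma}

\begin{proof}
Throughout Step C, the absolute values of the coefficients of each entry sum to
at most $2^h$. Fix a graph $H$. Before the substitution $x\leftarrow2^\beta$, take
a square submatrix of $W_H$ of maximum size with nonzero determinant $f$. The
coefficients of $f$ are integers of absolute value at most
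$n!\,2^{nh}\le2^{2nh}$.

Suppose that the substitution lowers the rank of $W_H$ by $t$. Then the submatrix
has corank at least $t$ at $x=2^\beta$, so $(x-2^\beta)^t$ divides $f$. The
quotient has integer coefficients because the divisor is monic. Hence the
coefficients of the terms of $f$ of lowest degree in $x$ are nonzero multiples
of $2^{\beta t}$. It follows that $t\le2nh/\beta\le\eps n/(2p)$.
\end{proof}

There are $p$ substitutions, so the final weighting satisfies
$\Lambda(W)\le\eps n$.

For the bit length, Lemma~\ref{lem:points} gives $\Delta_\tau=n^{O(1)}$. Since
$n/\rho_0=O(1/\eps)$, it gives $\Delta_x=((\log n)/\eps)^{O(1)}$ for the other
$6r=O(\log(1/\eps))$ indeterminates. Initially we may take $h=(n/\eps)^{O(1)}$,
and each substitution multiplies $h$ by $O(\Delta_xp/\eps)$. The final value of
$h$ is therefore
\[
 n^{O(1)}\big((\log n)/\eps\big)^{O(\log(1/\eps))}
 \ \le\ n^{O(1)}(1/\eps)^{O(\log(1/\eps))}.
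\]
The inequality is clear when $1/\eps\ge\log n$. Otherwise the second factor on
the left is $2^{O((\log\log n)^2)}\le n^{O(1)}$.

The exponents $\beta$ are found in $p$ arithmetic steps. The curves are then
evaluated by Lagrange's formula, and $W$ is assembled as in Steps A and B. This
takes a constant number of layers of iterated sums and products of integers,
whose number and length are polynomial in the final $h$. Each layer runs in time
polylogarithmic in $h$ with $h^{O(1)}$ processors. This completes the proof of
Theorem~\ref{thm:main}.

\section{Conclusion}

One explicit matrix with entries of polynomial length determines the maximum
matching size of every $n$-vertex graph up to an additive error of
$n2^{-\sqrt{\log n}}$, and it yields an NC approximation with the corresponding
relative error. The cost comes from $O(\log(1/\eps))$ rounds, each of which
multiplies the bit length by a polynomial in $1/\eps$ and $\log n$. If a round
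cost only a constant factor, the exact size would be computable in NC. We do not
know how to achieve this, nor how to extract a matching of the computed size
within the same bounds.

\appendix

\section{Proof of Lemma~\ref{lem:points}}\label{app:points}

\emph{The set.}
Put $\eta=\min\{1/2,\ \rho_0/(128m)\}$. Take vectors
$w_1,\dots,w_b\in\{\pm1\}^m$ such that
\[
 \Big|\frac1b\sum_{s=1}^b w_s(i)w_s(j)\Big|\le\eta\qquad\text{for all }i\ne j .
\]
An $\eta$-biased subset of $\{0,1\}^{\lceil\log m\rceil}$ gives such vectors with
$b=O((\log m/\eta)^2)$ \cite{AGHP}: let $w_s(i)$ be the character indexed by $i$,
evaluated at the $s$-th point. Take also a four-wise independent sample space of
sign vectors $\zeta\in\{\pm1\}^b$, of size $O(b^2)$ \cite{ABI}. Both
constructions are explicit and run within the stated bounds. Let $\cP(m,\rho_0)$
consist of the vectors $\sum_s\zeta_sw_s$.

\emph{Scaling.}
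The entries of the $M_i$ generate a field that embeds in $\mathbb C$. After
passing to a submatrix, we may assume that the $M_i$ are complex
$\rho\times\rho$ matrices with $\det\sum_iy_iM_i\ne0$. Consider the closure of the
orbit of the tuple $(M_i)$ under left and right multiplication by
$SL_\rho(\mathbb C)$. Choose a tuple in it that minimizes $\sum_i\|M_i\|_F^2$.
This tuple is nonzero, because the polynomial $\det\sum_iy_iM_i$ is constant on
the closure. No linear combination has larger rank than in the original tuple,
so it suffices to prove the lemma for the new one. Differentiating the norm along
traceless Hermitian directions shows that $\sum_iM_iM_i^*$ and $\sum_iM_i^*M_i$
are scalar matrices. They have the same trace, so after rescaling
\begin{equation}\label{eq:scaled}
 \sum_iM_iM_i^*=\sum_iM_i^*M_i=\mathrm{Id}.
\end{equation}

\emph{Removing crowded directions.}
Write each $M_i$ by its singular value decomposition. In total this gives at
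most $4m$ terms $\sigma_\alpha u_\alpha v_\alpha^*$, with unit vectors $u_\alpha$
and $v_\alpha$. By \eqref{eq:scaled},
\[
 \sum_\alpha\sigma_\alpha^2u_\alpha u_\alpha^*
 =\sum_\alpha\sigma_\alpha^2v_\alpha v_\alpha^*=\mathrm{Id}.
\]
Put $\lambda=32m/\rho$, so that $\lambda\eta\le1/4$. Let $E$ be the orthogonal
projection onto the eigenspaces of $\sum_\alpha u_\alpha u_\alpha^*$ with
eigenvalue at most $\lambda$. Define $E'$ in the same way from the $v_\alpha$.
Both sums have trace at most $4m$, so $E$ and $E'$ have corank at most $\rho/8$.
The matrices $\tilde M_i=EM_iE'$ then satisfy
\[
 \sum_i\|\tilde M_i\|_F^2\ge\tfrac34\rho,\qquad
 \sum_i\tilde M_i\tilde M_i^*\preceq\mathrm{Id},\qquad
 \sum_i\tilde M_i^*\tilde M_i\preceq\mathrm{Id}.
\]

\emph{Second moments.}
Put $Y_s=\sum_iw_s(i)\tilde M_i$, and
\[
 \Phi=\frac1b\sum_sY_sY_s^*,\qquad \Phi'=\frac1b\sum_sY_s^*Y_s .
\]
Let $\mathsf U$ have columns $Eu_\alpha$, and let $\mathsf V$ have columns
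$\sigma_\alpha E'v_\alpha$. Then $\|\mathsf U\|^2\le\lambda$ in operator norm, and
$\mathsf V\mathsf V^*=E'$. Expanding $\Phi$ gives
\[
 \Phi=\sum_i\tilde M_i\tilde M_i^*+\mathsf U\,\Gamma\,\mathsf U^*.
\]
Here $\Gamma_{\alpha\beta}=0$ if $\alpha$ and $\beta$ come from the same $M_i$, and
$|\Gamma_{\alpha\beta}|\le\eta\,|(\mathsf V^*\mathsf V)_{\alpha\beta}|$ otherwise.
Hence
\[
 \|\mathsf U\Gamma\mathsf U^*\|_F\le\lambda\eta\,\|\mathsf V^*\mathsf V\|_F
 =\lambda\eta\,\|E'\|_F\le\tfrac14\sqrt\rho .
\]
It follows that $\tr\Phi\ge\frac34\rho-\frac14\rho=\frac12\rho$ and
$\|\Phi\|_F\le\frac54\sqrt\rho$. Symmetrically, $\|\Phi'\|_F\le\frac54\sqrt\rho$.

\emph{Fourth moment.}
Let $Y=b^{-1/2}\sum_s\zeta_sY_s$ for a random $\zeta$ in the sample space. Then
$\mathbb E\tr YY^*=\tr\Phi$. In $\mathbb E\tr(YY^*)^2$, only the three pairings of
the four indices contribute. The terms with all four indices equal are
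nonnegative, so counting them three times gives an upper bound. We also have
\[
 |\tr(Y_sY_t^*Y_sY_t^*)|\le\|Y_sY_t^*\|_F^2=\tr(Y_s^*Y_sY_t^*Y_t).
\]
Therefore
\[
 \mathbb E\tr(YY^*)^2\ \le\ \|\Phi\|_F^2+2\|\Phi'\|_F^2\ \le\ 5\rho .
\]
By Cauchy--Schwarz, $\tr YY^*\le\sqrt{\rank Y\cdot\tr(YY^*)^2}$. Taking
expectations and applying Cauchy--Schwarz again gives
$(\rho/2)^2\le5\rho\cdot\mathbb E\rank Y$. So $\rank Y\ge\rho/20$ for some
$\zeta$. For the corresponding point $p$, the matrix $Y$ is a multiple of
$E(\sum_ip_iM_i)E'$. This proves the lemma.

\section{Proof of Claim~\ref{cl:blossom}}\label{app:blossom}

Let $B\in\cB$. The matrix $T[B]$ has a kernel vector with no zero entry, namely
the restriction of $\theta_B$. So for every $v\in B$, row and column $v$ are
combinations of the other rows and columns, and $\rank T[B-v]=\rank T[B]$. The
class of $B$ is not faulty, so $\rank T[B]=2\nu(H[B])$. Hence
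\[
 2\nu(H[B-v])\ \ge\ \rank T[B-v]=2\nu(H[B]).
\]
By Gallai's lemma, $H[B]$ is factor-critical. In particular $\rank T[B]=|B|-1$.

For the second statement, let $U=\bigcup_i(B_i\cup\{a_i\})$. Match each $a_i$ to a
neighbor in $B_i$, and complete the matching inside $B_i$. This is a perfect
matching of $H[U]$, so the loss of $H[U]$ equals $\corank T[U]$. If $\lambda$ is in
the kernel of $(Q_{a_iB_j})_{i,j}$, then $T\sum_j\lambda_j\theta_{B_j}$ is zero on
$D$ and on every $a_i$. Thus $\sum_j\lambda_j\theta_{B_j}$ is in the kernel of
$T[U]$. This map is injective, which proves the claim.

\section{Proof of Claim~\ref{cl:zero}}\label{app:zero}

Let $ua$ and $u'a'$ be distinct edges with $u,u'\in D$ and $a,a'\in A$. Since
$\kappa_a=\kappa_{a'}=0$, the coefficient of $y_{ua}y_{u'a'}$ in $F_2$ is
$\pm N_{aa'}\,\kappa_u\wedge\kappa_{u'}$. As $F_2$ vanishes,
\begin{equation}\label{eq:classes}
 N_{aa'}=0\quad\text{whenever $a$ and $a'$ have neighbors $u$ and $u'$ in
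 different classes.}
\end{equation}

Fix $a\in A'$, adjacent to a non-faulty class $P$. If $a$ also has a neighbor in
another class, then \eqref{eq:classes} applies for every $a'\in A$, and we are
done. So assume that $a$ is private to $P$, and let $\xi=(N_{a'a})_{a'\in A}$. By
\eqref{eq:classes}, $\xi$ is supported on vertices private to $P$. For every
component $B$, equation \eqref{eq:image} gives
\[
 \sum_{a'\in A}Q_{a'B}\,\xi_{a'}=(T\theta_B)^{\top}Ne_a
 =-\theta_B^{\top}TNe_a=-\theta_B^{\top}e_a=0 .
\]

Suppose that $\xi\ne0$. Then the rows of $Q$ indexed by the private vertices of
$P$ are linearly dependent. Let $A_0$ index a minimal dependent set of these
rows. Let $\cB_0$ be the set of components adjacent to $A_0$; it is nonempty, and
all of its members lie in $P$. For $a'\in A_0$, row $a'$ of $TK=0$ reads
$\sum_{B\in\cB_0}Q_{a'B}\,\phi_P=0$. So the columns of $Q[A_0,\cB_0]$ are
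dependent, and
\[
 |A_0|-1=\rank Q[A_0,\cB_0]\le|\cB_0|-1 .
\]
Every proper subset of $A_0$ indexes independent rows, so it is adjacent to at
least as many components as it has elements. By Hall's theorem, the vertices of
$A_0$ can be assigned distinct adjacent components in $\cB_0$. The corresponding
square submatrix of $Q$ has dependent rows. By Claim~\ref{cl:blossom}, a subgraph
of $H[P^+]$ has positive loss. This contradicts the fact that $P$ is not faulty,
and so $\xi=0$.

\section{Proof of Lemma~\ref{lem:direction}}\label{app:direction}

We first find disjoint vertex sets $U_1$ and $U_2$, of equal size at least
$\rho/8$ and joined by a perfect matching of $H$, such that
\begin{equation}\label{eq:block}
 \rank L(Y)=2\rank Y[U_1,U_2]
\end{equation}
for every $Y$ supported on the edges of $H$ between $U_1$ and $U_2$.

Let $z_v$ denote the rows of $Z$. The coefficient of $y_{uv}$ in $L$ is
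$\kappa_u\wedge\kappa_v$ in case (a), and $\kappa_u\wedge z_v-\kappa_v\wedge z_u$
in case (b). In case (b) the vectors $\kappa_u$ and $\kappa_v$ are dependent. So
in both cases the coefficient of an edge $e$ has the form
$\alpha_e\wedge\beta_e$. Choose a maximal family of $t$ edges whose $2t$ vectors
$\alpha_e,\beta_e$ are linearly independent. By maximality, every coefficient can
be written as $\alpha\wedge\beta$ with $\alpha$ in the span of these $2t$ vectors.
Hence $\rho\le4t$.

In case (a), the chosen edges are disjoint. Put one end of each in $U_1$ and the
other in $U_2$. The vectors $\kappa_v$, $v\in U_1\cup U_2$, are independent, so
\eqref{eq:block} holds.

In case (b), each chosen edge has an end $u$ with $\kappa_u\ne0$, and $\kappa_u$
lies in the plane spanned by $\alpha_e$ and $\beta_e$. So nonzero vectors $\kappa$
at the ends of different chosen edges are not parallel. There are two
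possibilities.
\begin{itemize}
\item At least $t/2$ chosen edges have $\kappa\ne0$ at both ends. Keep these
edges, and put one end of each in $U_1$ and the other in $U_2$. By the hypothesis
of (b), no edge of $H$ joins two different kept edges. So $Y$ is supported on the
kept edges, and \eqref{eq:block} follows from the independence of their vectors.
\item At least $t/2$ chosen edges $ua$ have $\kappa_u\ne0$ and $\kappa_a=0$. Keep
these edges, with the ends $u$ in $U_1$ and the ends $a$ in $U_2$. Their
coefficients are $\kappa_u\wedge z_a$, so the vectors $\kappa_u$ and $z_a$ are
independent and the edges are disjoint. Every edge $ua$ of $H$ with $u\in U_1$ and
$a\in U_2$ has coefficient $\kappa_u\wedge z_a$. This gives \eqref{eq:block}.
\end{itemize}

Now let $g$ and $g'$ be vectors of $n$ indeterminates. Define $Y(g,g')$ on the
edges of $H$ by
\[
 Y(g,g')_{uv}=g_uC_{uv}g'_v-g_vC_{vu}g'_u .
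\]
If $g$ and $g'$ are replaced by the indicator vectors of $U_1$ and $U_2$, then $Y$
is supported between these sets. Its block $Y[U_1,U_2]$ is then $C[U_1,U_2]$ with
the non-edges of $H$ set to zero. Apply \eqref{eq:curve} to the curve $C$, taking
as coefficient matrices the matrix units at the edges between $U_1$ and $U_2$,
and zero at all other positions. The generic rank is $|U_1|$, because of the
perfect matching. So this block has rank at least $|U_1|/20$. By
\eqref{eq:block},
\[
 \rank L(Y(g,g'))\ \ge\ \rho/160 .
\]

The matrix $L(Y(g,g'))$ is linear in $g'$. The coefficient of $g'_v$ is the image
under $L$ of a weighting supported on the edges at $v$. Such a weighting has rank
at most $2$, so the coefficient has rank at most $4$. The same holds for $g$.
Apply \eqref{eq:curve} over $\F(g)$ to substitute $g'=\gamma(s')$, which leaves
rank at least $\rho/3200$. Apply it again over $\F(s')$ to substitute
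$g=\gamma(s)$. Both applications are valid because $\rho/3200\ge c\rho\ge\rho_0$.
The resulting matrix is $L(X(s,s')_H)$, and its rank is at least
$\rho/64000=c\rho$.

\end{document}
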